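\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{problem}[equation]{Problem}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem*{restatemain}{Theorem~\ref{thm:main}}
\newtheorem*{restatealg}{Theorem~\ref{thm:algorithm}}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calT}{\mathcal{T}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\hull}{hull}

\title{Levy cycles are the only obstruction for\\ postsingularly finite entire maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

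\begin{document}
\maketitle

\begin{abstract}
We show that a postsingularly finite, topologically entire map of the plane is Thurston equivalent to an entire function if and only if it has no Levy cycle. This extends Thurston's characterisation of polynomials to all transcendental entire maps of finite type.

The proof starts by repeatedly lifting a system of arcs based at infinity. Intersections which survive lifting can be surgered into a Levy cycle, and so without one the system is eventually periodic. An extremal length estimate then shows that the pullback map moves distant points of Teichm\"uller space inwards.

The first step is quantitative. As a consequence, whether a twist of a fixed topological polynomial is equivalent to a polynomial can be decided in time polynomial in the word length of the twist.
\end{abstract}

\noindent\textbf{Mathematics Subject Classification (2020):} 37F20, 37F10, 57K20

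\section{Introduction}

Fix a set $P$ of $n \geq 3$ \emph{marked points} in the plane. A map $f \colon \RR^2 \to \RR^2$ is \emph{topologically entire} if there are orientation-preserving homeomorphisms $\phi, \psi \colon \RR^2 \to \CC$ such that $\phi \circ f \circ \psi^{-1}$ is an entire function which is not affine. It is a \emph{Thurston map} if additionally $f(P) \subseteq P$ and $f$ is a covering over $\RR^2 - P$, so that $P$ contains its critical and asymptotic values. Its degree may be infinite. It is \emph{realised} if $\phi$ and $\psi$ can be chosen to be isotopic relative to $P$, that is, if $f$ is Thurston equivalent to an entire function.

A \emph{curve} is a simple closed curve in $\RR^2 - P$ which encloses at least two, but not all, of the marked points. A \emph{lift} of a curve or an arc is a component of its preimage which $f$ maps homeomorphically onto it.

\begin{definition}
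A \emph{Levy cycle} for $f$ is a sequence of curves $c_0, \ldots, c_r = c_0$, with $r \geq 1$, in which each $c_{j+1}$ is isotopic to a lift of $c_j$.
\end{definition}

\begin{problem}[The Realisation Problem]
Given a Thurston map $f$, determine whether or not $f$ is realised.
\end{problem}

For a homeomorphism, a Levy cycle is a periodic orbit of curves. So this is a higher degree counterpart of the reducibility problem for mapping classes \cite{BMW}. Bell placed that problem in $\mathbf{NP}$ by bounding the size of an invariant multicurve \cite{Bell}, and polynomial time solutions are now known \cite{BellWebb, Baroni}. Our starting point is the same question for Thurston maps: how long can one search for an invariant curve before it must appear? The answer turns out not to depend on the degree, which is what gives access to transcendental maps.

In Section~\ref{sec:frames} we introduce \emph{frames}, which are filling systems of arcs based at infinity, and describe how to lift them. In Section~\ref{sec:finding} we show that, after polynomially many lifts, either a Levy cycle is visible or consecutive frames are close (Theorem~\ref{thm:dichotomy}). In particular, if there is no Levy cycle then the frames are eventually periodic.

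In Section~\ref{sec:realising} we use this periodicity to find many independent ways of passing between any two marked points. These bound extremal lengths along Teichm\"uller rays and give our main result:

\begin{restatemain}
A Thurston map is realised if and only if it has no Levy cycle. The entire function realising it is unique up to affine conjugacy.
\end{restatemain}

(With fewer than three marked points there are no curves, Teichm\"uller space is a point and the statement is trivial.) For maps of finite degree this is Thurston's theorem \cite{DH} together with the work of Berstein and Levy \cite[Chapter~10]{Hubbard}; our proof uses neither. Hubbard, Schleicher and Shishikura proved it for exponential maps \cite{HSS}. It has since been extended to further families by Shemyakov \cite{Shemyakov} and to maps with a small postsingular set by Prochorov \cite{Prochorov}; see also \cite{MPR}. As far as we are aware the general case was open. We place no restriction on the order of growth or on the number of critical points and asymptotic tracts. The argument does rely on infinity having no finite preimage, and it says nothing about maps with poles.

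Lastly, in Section~\ref{sec:deciding}, we return to complexity. Let $\Mod$ denote the pure mapping class group of $(\RR^2, P)$, with a fixed finite generating set.

\begin{restatealg}
Fix a Thurston map $f_0$ of finite degree. Given a word $h \in \Mod$ of length $\ell$, we can decide whether $h \circ f_0$ is realised, and find either the polynomial or a Levy cycle, in $O(\ell^n)$ operations.
\end{restatealg}

This is the general form of Hubbard's twisted rabbit problem, whose original case was solved by Bartholdi and Nekrashevych \cite{BN}. It was known to be decidable \cite{BBY, BLMW}, and for hyperbolic polynomials there is a fast solution by contraction \cite{Nekrashevych}. We know of no earlier general bound on its complexity.

Several ingredients are borrowed. Frames and their lifting are dual to the trees of Belk, Lanier, Margalit and Winarski \cite{BLMW}, who studied the dynamics of lifting in finite degree by using Thurston's theorem. The monotonicity of intersection numbers is due to Pilgrim and Tan Lei \cite{PT}, and our surgery is of the kind used to build bicorn curves \cite{PS}. Lemma~\ref{lem:expansion} plays the role of Poirier's expansion condition \cite{Poirier}. Spreading a curve over many preimages to lower its extremal length is close in spirit to D.~Thurston's criterion for rational maps \cite{DThurston}.

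\subsection{Notation}
\label{sub:notation}

All isotopies are relative to $P$. We write:
\begin{itemize}
\item $\iota(c, e)$ for the geometric intersection number of $c$ and $e$,
\item $D(c)$ for the closed disk bounded by a simple closed curve $c$, and
\item $\hull(\Gamma)$, where $\Gamma \subset \RR^2 - P$ is a finite connected graph, for the disk obtained by filling in the bounded complementary components of a regular neighbourhood of $\Gamma$.
\end{itemize}

Iterates of a Thurston map $f$ are Thurston maps, and isotopies lift through $f$. We also use three standard facts.
\begin{enumerate}
\item[(F1)] Let $\Omega$ be a simply connected domain containing at most one marked point. Each component of $f^{-1}(\Omega)$ is simply connected, and $f$ is modelled there on a power map or on the exponential map. So it contains at most one point of $f^{-1}(P) \supseteq P$.
\item[(F2)] If $c'$ is a lift of a simple closed curve $c$ then, by the argument principle, $f$ maps $D(c')$ homeomorphically onto $D(c)$. So $c'$ encloses no more marked points than $c$ does. Moreover $c$ cannot enclose all of $P$, as $f$ would then be a homeomorphism outside of $c'$ too.
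\item[(F3)] If $f$ maps a graph $\Gamma'$ homeomorphically onto $\Gamma$ then $\partial \hull(\Gamma')$ is a lift of $\partial \hull(\Gamma)$. This follows by lifting a regular neighbourhood of $\Gamma$ and applying (F2) to its outer boundary.
\end{enumerate}

\subsection{Model of computation}

In Sections~\ref{sec:frames} and~\ref{sec:finding} implied constants depend only on $n$, unless we say otherwise. In Section~\ref{sec:deciding} they may also depend on $f_0$, and operations are counted as in \cite[Section~1.2]{Bell}.

\section{Frames}
\label{sec:frames}

\begin{definition}
A \emph{line} is a properly embedded copy of $\RR$ in the plane which avoids $P$ and has marked points on both sides. A \emph{frame} is a set of disjoint, pairwise non-isotopic lines such that any two marked points are separated by one of them. The components of its complement are its \emph{regions}.
\end{definition}

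We consider these up to isotopy. Each region is a disk containing at most one marked point. In the tree dual to a frame every vertex of valence less than three is marked, and so a frame has at most $2n - 3$ lines.

\subsection{The graph of frames}

Let $G$ be the graph whose vertices are the frames, in which two frames are adjacent if one contains the other. We write $d$ for its path metric. This is the one-skeleton of the tree complex of \cite{BLMW}. It is connected and locally finite and $\Mod$ acts on it with finitely many orbits. The action is free: a pure mapping class which fixes a frame fixes every leaf of the dual tree, and so fixes every line and every region.

The \emph{length} of a curve or line $c$ with respect to a frame $A$ is
\[ |c|_A = \max\Big(1, \sum_{a \in A} \iota(c, a)\Big). \]
For given $A$, only finitely many curves and lines have length below any given bound.

\begin{lemma}
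\label{lem:lengths}
For all frames $A$ and $B$ and all curves or lines $c$ and $e$,
\[ \iota(c, e) \leq 8 \, |c|_A |e|_A \quad \textrm{and} \quad |c|_B \leq (16n)^{d(A, B)} |c|_A. \]
\end{lemma}

\begin{proof}
Realise everything by geodesics in a complete hyperbolic metric on $\RR^2 - P$. Then $A$ cuts $c$ into at most $2|c|_A$ arcs, and similarly for $e$. An arc of $c$ meets an arc of $e$ at most twice. Otherwise three points which are consecutive along the second arc give two disks on opposite sides of the first. Each of these must contain a marked point, but they lie in a single region. This proves the first inequality. If $B$ is adjacent to $A$ then each of its lines has length one with respect to $A$, and so the second follows from the first.
\end{proof}

\subsection{Lifting}

Fix a Thurston map $f$. The preimage of a line is a locally finite union of disjoint, properly embedded copies of $\RR$, each of which is a lift. Let $f^* A$ be the set of isotopy classes of those components of $f^{-1}(A)$ which have marked points on both sides.

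\begin{lemma}
If $A$ and $B$ are frames then so are $f^*A$ and $f^*B$, and $d(f^* A, f^* B) \leq d(A, B)$.
\end{lemma}

\begin{proof}
By (F1), any two marked points lie in different components of the complement of $f^{-1}(A)$, and so are separated by one of its components. If $A \subseteq B$ then $f^* A \subseteq f^* B$.
\end{proof}

Given a frame $A_0$ we write $A_j = (f^*)^j A_0$. Note that $A_j = (f^j)^* A_0$, since a lift of an arc with all marked points on one side has the same property.

\begin{definition}
A \emph{lineage} on an interval of integers $[s, t]$ is a sequence $c_s, \ldots, c_t$ of curves, or of lines, in which each $c_{j+1}$ is isotopic to a lift of $c_j$.
\end{definition}

Every line of $A_N$ is the last term of a lineage $a_0, \ldots, a_N$ with $a_j \in A_j$.

\begin{lemma}
\label{lem:monotone}
For lineages $(c_j)$ and $(e_j)$, the numbers $\iota(c_j, e_j)$ and $|c_j|_{A_j}$ are non-increasing in $j$.
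\end{lemma}

\begin{proof}
If $c'$ is a lift of $c$ then $f$ maps $c' \cap f^{-1}(Y)$ bijectively onto $c \cap Y$, for any set $Y$. Apply this to $Y = e_j$ and to $Y = A_j$, with $c = c_j$ in minimal position.
\end{proof}

\section{Finding Levy cycles}
\label{sec:finding}

We first show that intersections which survive lifting enclose a new lineage of curves.

\begin{lemma}
\label{lem:surgery}
Let $(c_j)$ and $(e_j)$ be lineages on $[s, t]$, where $s < t$, such that
\[ \iota(c_t, e_t) > \tfrac{3}{4} \, \iota(c_s, e_s). \]
Suppose that either:
\begin{enumerate}
\item[(a)] both consist of curves,
\item[(b)] the $c_j$ are curves, the $e_j$ are lines and $\iota(c_t, e_t) \geq 4$, or
\item[(c)] both consist of lines and $\iota(c_t, e_t) \geq 6$.
\end{enumerate}
Then there is a lineage of curves $(\gamma_j)$ on $[s, t]$ with $|\gamma_s|_{A_s} \in O(|c_s|_{A_s} + |e_s|_{A_s})$. In cases (a) and (b), $\gamma_t$ encloses more marked points than $c_t$ does.
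\end{lemma}

\begin{proof}
Realise $c_s$, $e_s$ and $A_s$ by geodesics. Given representatives of $c_j$ and $e_j$ in minimal position, take the lifts of them which represent $c_{j+1}$ and $e_{j+1}$. Put these in minimal position by moving only $e_{j+1}$, across innermost unmarked bigons, including those with a corner at infinity. Then $f$ injects $c_{j+1} \cap e_{j+1}$ into $c_j \cap e_j$. So, of the $i = \iota(c_s, e_s)$ original intersection points, fewer than $i/4$ are lost by time $t$.

Call a subarc of $e_s$ between consecutive intersection points \emph{persistent} if both of its endpoints survive. A persistent arc is never moved across a bigon; at each step it is simply replaced by a lift.

In cases (a) and (b) consider the subarcs lying outside of $D(c_s)$. No two share an endpoint and there are $i/2$ or $i/2 - 1$ of them respectively. This is at least $i/4$ and so one is persistent. Let $\Gamma_j$ be the union of $c_j$ with this arc at time $j$. In case (c) choose $\lfloor i/3 \rfloor \geq i/4$ disjoint triples of intersection points, each consecutive along $e_s$. One of these triples survives. Let $\Gamma_j$ be the union of the two resulting persistent arcs with the shortest segment of $c_j$ containing the triple.

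In every case $f$ maps $\Gamma_{j+1}$ homeomorphically onto $\Gamma_j$. So, by (F3), $\gamma_j = \partial \hull(\Gamma_j)$ has $\gamma_{j+1}$ as a lift. At time $t$ each persistent arc cobounds a disk with a subarc of $c_t$, and by minimal position this disk contains a marked point. In cases (a) and (b) it can be chosen outside of $D(c_t)$. In case (c) there are two such disks, on opposite sides of $c_t$. Hence $\gamma_t$ encloses at least two marked points, and more than $c_t$ does in cases (a) and (b). By (F2) every $\gamma_j$ is a curve. Finally, $\gamma_s$ runs along each edge of $\Gamma_s$ at most twice, which bounds its length.
\end{proof}

The ratio required by this lemma can always be found on a subinterval. If two lineages on $[s, t]$ start with at most $2^{O(k)}$ intersections and end with at least one, then their intersection number can drop by a factor of $3/4$ only $O(k)$ times. So, by Lemma~\ref{lem:monotone}, the ratio condition holds on a subinterval of length $\lfloor (t - s)/O(k) \rfloor$.

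Now fix $A_0$ and an integer $k \geq 2$ with $d(A_0, A_1) \leq k$. Then $d(A_j, A_{j+1}) \leq k$ for every $j$. A Levy cycle is \emph{short at time $j$} if each of its curves meets each line of $A_j$ at most twice. By Lemma~\ref{lem:monotone} it is then short at all later times.

\begin{proposition}
\label{prop:long_lineage}
For each $b \geq 1$ there is a constant $C = C(b, n)$ with the following property. If there is a lineage of curves $(c_j)$ on $[s, t]$ with
\[ |c_s|_{A_s} \leq 2^{bk} \quad \textrm{and} \quad t - s \geq C k^{n-2} \]
then $f$ has a Levy cycle which is short at time $t$.
\end{proposition}

\begin{proof}
We show, by downwards induction on $w$ and for all $b$ at once, that if $c_t$ encloses at least $w$ marked points then $t - s \geq C k^{n-w}$ suffices. The case $w = n$ is vacuous and the case $w = 2$ is the proposition. In this proof implied constants may depend on $b$.

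Let $u = t - n$. For $0 \leq r \leq n - 2$, the shifted sequence $(c_{j+r})$ is a lineage on $[s, u]$. By Lemmas~\ref{lem:lengths} and~\ref{lem:monotone} we have that $|c_{j+r}|_{A_j} \leq 2^{O(k)}$ throughout. Suppose that, for some such $r$, either:
\begin{itemize}
\item $\iota(c_{u+r}, c_u) > 0$, or
\item $\iota(c_{u+r}, a) \geq 4$ for some line $a \in A_u$.
\end{itemize}
Pair $(c_{j+r})$ with $(c_j)$ in the first case, and with a lineage of lines $a_j \in A_j$ ending at $a$ in the second. The pair starts with at most $2^{O(k)}$ intersections. So Lemma~\ref{lem:surgery} applies on a subinterval of length $\lfloor (u - s)/O(k) \rfloor$. It gives a lineage of curves whose initial length is at most $2^{O(k)}$ and whose last curve, by (F2), encloses at least $w + 1$ marked points. If $C$ is large enough then the inductive hypothesis applies to this lineage and we are done.

Otherwise $c_u, \ldots, c_{u+n-2}$ are pairwise disjoint, by Lemma~\ref{lem:monotone}, and each meets each line of $A_u$ at most twice. There are at most $n - 2$ disjoint, non-isotopic curves and so two of these are isotopic. The curves between them form a Levy cycle which is short at time $u$.
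\end{proof}

\begin{theorem}
\label{thm:dichotomy}
There is a constant $C = C(n)$ with the following property. Suppose that $B_0$ is a frame with $d(A_0, B_0) \leq k$ and that $N \geq C k^{n-1}$. Then either $f$ has a Levy cycle which is short at time $N$, or each line of $A_N$ meets each line of $B_N = (f^*)^N B_0$ at most five times.
\end{theorem}

\begin{proof}
Suppose that a line of $A_N$ meets a line of $B_N$ at least six times. These are the last terms of lineages $a_j \in A_j$ and $b_j \in B_j$. As $d(A_j, B_j) \leq k$, Lemma~\ref{lem:lengths} shows that $|b_j|_{A_j}$ and $\iota(a_0, b_0)$ are at most $2^{O(k)}$. Lemma~\ref{lem:surgery}(c) now gives a lineage of curves, of initial length at most $2^{O(k)}$, on a subinterval of length $\lfloor N/O(k) \rfloor$. Apply Proposition~\ref{prop:long_lineage} to it.
\end{proof}

\begin{corollary}
\label{cor:periodic}
If $f$ has no Levy cycle then the sequence $A_0, A_1, \ldots$ is eventually periodic.
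\end{corollary}

\begin{proof}
As there are finitely many orbits of frames, there is an $M$ such that, for each frame $A$, at most $M$ frames have all of their lines meeting each line of $A$ at most five times. Apply Theorem~\ref{thm:dichotomy} with $B_0 = A_1, \ldots, A_M$ in turn, increasing $k$ as needed. For large $N$ it follows that two of $A_N, \ldots, A_{N+M}$ are equal.
\end{proof}

\section{Realising Thurston maps}
\label{sec:realising}

Until Theorem~\ref{thm:main} we assume that $f$ has no Levy cycle and fix a frame $A_0$. By Corollary~\ref{cor:periodic} there are only finitely many frames $A_j$.

\subsection{Routes}

For each marked point choose a \emph{leg}: an arc from it to infinity inside of its region of $A_0$. Let $\calA$ consist of these legs and the lines of $A_0$. These arcs cut the plane into unmarked disks. Let $\Delta$ be the dual graph, which has a vertex in each disk and an edge crossing each arc. The edge crossing a leg is a loop around its marked point. The graph $\Delta_N = f^{-N}(\Delta)$ is then dual to $f^{-N}(\calA)$.

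\begin{lemma}
\label{lem:expansion}
For each $L$ and all sufficiently large $N$, no connected subgraph of $\Delta_N$ with at most $L$ edges has two marked points in its hull.
\end{lemma}

\begin{proof}
Suppose that $\Gamma$ is such a subgraph and let $\Gamma^j = f^j(\Gamma) \subseteq \Delta_{N-j}$. The hull of each $\Gamma^j$ contains at least two marked points. If not then, by (F1) applied to $f^j$, the graph $\Gamma$ would lie in a simply connected domain containing at most one marked point.

The total number of vertices and edges of $\Gamma^j$ is at most $2L + 1$ and is non-increasing in $j$. So it is constant for at least $N/(2L+1) - 1$ consecutive steps, during which $f \colon \Gamma^j \to \Gamma^{j+1}$ is a homeomorphism. By (F2) and (F3), the boundaries of these hulls form a lineage of curves when taken in reverse order.

Now $\partial \hull(\Gamma^j)$ crosses $f^{-(N-j)}(A_0)$ at most $2L$ times and so has length at most $2L$ with respect to $A_{N-j}$. These curves therefore lie in a finite set which does not depend on $N$. If $N$ is large then the lineage repeats a curve, which gives a Levy cycle.
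\end{proof}

A \emph{strand} of level $N$ is a lift under $f^N$ of the interior of an arc of $\calA$. A strand either has both ends at infinity or joins a point of $f^{-N}(P)$ to infinity. The first kind includes lifts of legs which run out to infinity along an asymptotic tract.

\begin{definition}
A \emph{route} of level $N$ is either a strand with both ends at infinity, or the union of two strands with a common finite endpoint, pushed slightly off that endpoint to one side. Routes are \emph{independent} if no two of them use the same strand.
\end{definition}

\begin{proposition}
\label{prop:routes}
There is a finite set of lines $\calL$ with the following property. For each $M$ there is an $N$ such that any two marked points are separated by a line of $\calL$ which is isotopic to $M$ independent routes of level $N$.
\end{proposition}

\begin{proof}
Let $\calL$ be the set of lines which are disjoint from at least one of the frames $A_j$. This is finite. A route of level $N$ does not cross $f^{-N}(A_0)$, so if it separates two marked points then it represents a line of $\calL$. By the pigeonhole principle it is enough to show that, for each $M$ and all large $N$, any two marked points $p$ and $p'$ are separated by each of $M$ independent routes.

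Let $\Omega$ be a component of the complement of $f^{-N}(A_0)$. By (F1), the part of $\Delta_N$ dual to the strands inside of $\Omega$ is one of:
\begin{itemize}
\item a single vertex, if $\Omega$ lies over an unmarked region,
\item a cycle around the unique point of $f^{-N}(P)$ in $\Omega$, or
\item a bi-infinite path, if $\Omega$ is a tract.
\end{itemize}
Let $\Omega_0 \ni p, \Omega_1, \ldots, \Omega_m \ni p'$ be the chain of components from $p$ to $p'$, and let $l_i$ be the lifted line between $\Omega_{i-1}$ and $\Omega_i$. We find the required routes in each of the following cases.
\begin{enumerate}
\item If $m \geq M$ then we use $l_1, \ldots, l_M$.
\item Suppose that the cycle around $p$ has at least $2M$ edges. Group the strands ending at $p$ into pairs. Push each pair off $p$ into the sector which is bordered by $l_1$, so that the resulting route separates $p$ from $l_1$. The same applies to $p'$.
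\item Suppose that, for some $0 < i < m$, the edges dual to $l_i$ and $l_{i+1}$ attach to the cycle or path of $\Omega_i$ at vertices which are at least $M$ apart. For a path, each strand dual to an edge between them is a route separating $l_i$ from $l_{i+1}$. For a cycle, both arcs between these vertices have at least $M$ edges and we pair strands from one arc with strands from the other.
\end{enumerate}
If none of these cases occurs then the cycles around $p$ and $p'$ lie in a connected subgraph of $\Delta_N$ with at most $M^2 + 5M$ edges. For large $N$ this contradicts Lemma~\ref{lem:expansion}.
\end{proof}

\subsection{Extremal length}

Let $\calT$ be the Teichm\"uller space of $\RR^2 - P$, with the Teichm\"uller metric $d_\calT$. Its points are classes of homeomorphisms $\phi \colon \RR^2 \to \CC$, up to isotopy and affine maps. The \emph{pullback map} $\sigma \colon \calT \to \calT$ sends $[\phi]$ to the class $[\psi]$ for which $\phi \circ f \circ \psi^{-1}$ is entire. It is well defined, and $f$ is realised if and only if $\sigma$ has a fixed point \cite{HSS, MPR}. A $K$--quasiconformal map from $x$ to $y$ lifts to one from $\sigma(x)$ to $\sigma(y)$, and so $\sigma$ does not increase distances. Fix a basepoint $x_0 \in \calT$.

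A line $a$ can be closed up near infinity through either of its sides, giving simple closed curves $c^+(a)$ and $c^-(a)$ which enclose the marked points on those sides. Let $\Ext_x(a)$ be the larger of their extremal lengths at $x \in \calT$. A loop around a single marked point has extremal length zero.

\begin{lemma}
\label{lem:detect}
There is a constant $C_0$ with the following property. If $\calL' \subseteq \calL$ and any two marked points are separated by a line of $\calL'$ then, for each $x \in \calT$,
\[ e^{2 d_\calT(x_0, x)} \leq C_0 \max_{a \in \calL'} \Ext_x(a). \]
\end{lemma}

\begin{proof}
There are finitely many subsets $\calL'$ and so we may fix one. For a measured lamination $\mu$ let $I(\mu)$ be the sum of $\iota(\mu, c^\pm(a))$ over $a \in \calL'$ and both signs. We claim that $I(\mu) > 0$ whenever $\mu \neq 0$. If not, let $\lambda$ be a minimal component of $\mu$ and let $p$ and $p'$ be marked points in the smallest disk containing $\lambda$. For each $a$, the complement of the disjoint disks $D(c^+(a))$ and $D(c^-(a))$ is a pair of pants, and so $\lambda$ can be isotoped into one of these disks. Hence no line of $\calL'$ separates $p$ from $p'$, which is a contradiction.

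By compactness of the space of projective measured laminations, $\Ext_{x_0}(\mu) \leq C I(\mu)^2$ for some constant $C$. Minsky's inequality $\iota(\mu, c)^2 \leq \Ext_x(\mu) \Ext_x(c)$ \cite[Lemma~5.1]{Minsky} then bounds $\Ext_{x_0}(\mu)/\Ext_x(\mu)$ by a constant multiple of $\max_a \Ext_x(a)$. The supremum of this ratio over $\mu$ is $e^{2 d_\calT(x_0, x)}$, by Kerckhoff's formula \cite{Kerckhoff}.
\end{proof}

Let $q$ be an integrable holomorphic quadratic differential on $x_0$ of unit area, and let $x_t$ be the point at distance $t$ along its Teichm\"uller ray. Write $K = e^{2t}$. We need to replace the Teichm\"uller map by one which is conformal near the punctures, losing only a constant factor in the dilatation.

\begin{lemma}
\label{lem:cutoff}
There is a neighbourhood $U$ of $P \cup \{\infty\}$ in $x_0$, depending only on $q$, with the following property. For each $t$ there is a $44K$--quasiconformal map $\theta \colon x_0 \to x_t$ which is isotopic to the Teichm\"uller map, conformal on $U$ and smooth away from finitely many points.
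\end{lemma}

\begin{proof}
In natural coordinates for $q$ the Teichm\"uller map is $(\xi, \eta) \mapsto (K\xi, \eta)$. Choose $r_0$ so that the $r_0$--neighbourhoods of the punctures are disjoint flat cones. Each is a union of quadrants, on which we write $r = (\xi^2 + \eta^2)^{1/2}$. Let $\chi(r)$ be a smooth non-decreasing function which is $0$ for $r \leq r_0/2$, is $1$ for $r \geq r_0$ and has $\chi' \leq 3/r_0$. On each of these quadrants define
\[ \theta(\xi, \eta) = \big(\xi + (K-1)\chi(r)^2 \xi, \ \eta\big). \]
This preserves the axes, so it is well defined on each cone, and it agrees with the Teichm\"uller map when $r \geq r_0$. It is conformal where $r < r_0/2$. Its derivative is $\left(\begin{smallmatrix} \alpha & \beta \\ 0 & 1 \end{smallmatrix}\right)$ where
\[ 1 + (K-1)\chi^2 \leq \alpha \leq 7K \quad \textrm{and} \quad |\beta| \leq 6(K-1)\chi. \]
So its dilatation is at most $(\alpha^2 + \beta^2 + 1)/\alpha \leq 7K + 36K + 1$.
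\end{proof}

\begin{proposition}
\label{prop:inwards}
For each $q$ there are $N$ and $t$ such that $d_\calT(x_0, \sigma^N(x_t)) < t - 1$.
\end{proposition}

\begin{proof}
We may assume that the arcs of $\calA$ are smooth in $x_0$ and radial near their ends. Shrink $U$ to a union of small, disjoint round disks, which the arcs meet only in these radial ends. Thicken the segments $\alpha - U$, for $\alpha \in \calA$, to disjoint rectangles with their ends on $\partial U$. Foliate each rectangle smoothly by a family of paths parallel to $\alpha$, indexed by $[0, 1]$. By the Cauchy--Schwarz inequality there is a constant $E$, depending only on $q$, such that in any conformal metric on one of these rectangles
\begin{equation}
\label{eq:rectangle}
(\textrm{average length of its paths})^2 \leq E \cdot (\textrm{its area}).
\end{equation}
Let $C_1 = (88E)^{1/2} + (88\pi)^{1/2}$ and choose $M$ so that $C_0 C_1^2/M < e^{-2}$. Let $N$ be given by Proposition~\ref{prop:routes}, and let $a \in \calL$ be isotopic to $M$ independent routes of level $N$. We claim that
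\begin{equation}
\label{eq:claim}
\Ext_{\sigma^N(x_t)}(a)^{1/2} \leq C_1 (K/M)^{1/2} + C_2
\end{equation}
where $C_2$ does not depend on $t$.

To prove this, identify $\sigma^N(x_0)$ with $\CC$, so that $f^N$ becomes an entire function $F$, and let $V = F^{-1}(U)$. The map $\theta$ of Lemma~\ref{lem:cutoff} lifts to a $44K$--quasiconformal map $\tilde\theta \colon \sigma^N(x_0) \to \sigma^N(x_t)$ which is conformal on $V$. Given a conformal metric $\rho$ of unit area on $\sigma^N(x_t)$, consider the metric
\[ \hat\rho = (\rho \circ \tilde\theta) \, \|D\tilde\theta\| \]
on $\CC$. The $\rho$--length of $\tilde\theta(\gamma)$ is at most the $\hat\rho$--length of $\gamma$. The $\hat\rho$--area of $\CC$ is at most $44K$, while that of $V$ is at most $1$. We will build representatives of $c^\pm(a)$ which are short for $\hat\rho$.

Each route crosses one or two lifted rectangles and otherwise lies in $V$. Thicken it to a band of parallel lines, indexed by $[0, 1]$, which follow the paths of these rectangles and otherwise lie in $V$. To do this we continue the paths radially into $U$ and lift them, and join two strands with a common endpoint by concentric arcs around it. Choose $r_1$ so that the disk $|z| < r_1$ contains $P$ and all of the rectangles and joining arcs used by the $M$ routes. Let $r_2 = e^M r_1$. None of these choices depends on $t$ or $\rho$. We now make three estimates.
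\begin{enumerate}
\item The routes are independent and so use disjoint rectangles. Hence for one of them these have total $\hat\rho$--area at most $44K/M$. As $F$ is conformal on each rectangle, \eqref{eq:rectangle} shows that the lines of this band have average length at most $(88EK/M)^{1/2}$ inside of them.
\item Truncate the lines of this band at their first and last intersections with the circle $|z| = r_2$. The truncated lines sweep out a compact part of the band. So, by the Cauchy--Schwarz inequality and the bound on the area of $V$, their average length in $V$ is at most some $C_2$ which is independent of $t$ and $\rho$.
\item If $\Lambda(r)$ is the $\hat\rho$--length of the circle $|z| = r$ then
\[ \int_{r_1}^{r_2} \Lambda(r)^2 \, \frac{dr}{r} \leq 2\pi \cdot 44K. \]
So there is an $r \in [r_1, r_2]$ with $\Lambda(r) \leq (88\pi K/M)^{1/2}$.
\end{enumerate}
Choose a line of the band whose truncated length is at most the average, and truncate it further at its first and last intersections with $|z| = r$. Its two discarded ends are disjoint and cut the exterior of this circle into two unmarked sectors. Closing the truncated line by either arc of the circle, and pushing this arc out through its sector, shows that the two resulting loops are homotopic to $c^+(a)$ and $c^-(a)$. Each has $\hat\rho$--length at most $C_1 (K/M)^{1/2} + C_2$. As $\rho$ was arbitrary, this proves \eqref{eq:claim}.

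By Proposition~\ref{prop:routes}, the lines $a$ to which \eqref{eq:claim} applies separate every pair of marked points. So by Lemma~\ref{lem:detect}, after increasing $C_2$,
\[ e^{2 d_\calT(x_0, \sigma^N(x_t))} \leq C_0 \big(C_1 (K/M)^{1/2} + C_2\big)^2. \]
By our choice of $M$, the right-hand side is less than $e^{-2} K = e^{2(t-1)}$ when $t$ is large.
\end{proof}

\subsection{The fixed point}

The following strict contraction property is standard \cite{DH, HSS}. We include the short proof.

\begin{lemma}
\label{lem:strict}
For any Thurston map, $d_\calT(\sigma^n(x), \sigma^n(y)) < d_\calT(x, y)$ whenever $x \neq y$.
\end{lemma}

\begin{proof}
Let $q$ be the differential of the Teichm\"uller map from $x$ to $y$ and let $F \colon \sigma^n(x) \to x$ be the entire function representing $f^n$. If the distance is preserved then the lift of this Teichm\"uller map is extremal. By Teichm\"uller's uniqueness theorem, $F^* q$ is then a positive multiple of an integrable holomorphic quadratic differential on $\CC - P$.

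If $F$ has infinite degree then $F^* q$ has infinite area, a contradiction. Suppose that it has finite degree $\delta \geq 2^n$. The differential $q$ has at least three finite poles. These have at least $3\delta - 2(\delta - 1) > n$ non-critical preimages, each of which is a pole of $F^* q$. This is again a contradiction.
\end{proof}

\begin{theorem}
\label{thm:main}
A Thurston map is realised if and only if it has no Levy cycle. The entire function realising it is unique up to affine conjugacy.
\end{theorem}

\begin{proof}
Suppose that $f$ is an entire function. As $f^{-1}(P)$ strictly contains $P$, the Schwarz lemma shows that a lift of a closed geodesic of $\CC - P$ is strictly shorter than it in the hyperbolic metric. So there is no Levy cycle.

Conversely, suppose that $f$ has no Levy cycle. For each direction $q$ at $x_0$, let $N$ and $t$ be given by Proposition~\ref{prop:inwards}. The same inequality holds, with the same $N$ and $t$, for all nearby directions. The sphere of directions is compact and so finitely many pairs $(N, t)$ suffice. Let $T$ be the largest of these values of $t$.

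Let $y \in \calT$ satisfy $d_\calT(x_0, y) \geq T$, and take the pair $(N, t)$ for the direction of $y$. Then $x_t$ lies on the geodesic from $x_0$ to $y$ and so
\[ d_\calT(x_0, \sigma^N(y)) \leq d_\calT(x_0, \sigma^N(x_t)) + d_\calT(x_t, y) < d_\calT(x_0, y) - 1. \]
Therefore the orbit of $x_0$ under $\sigma$ returns infinitely often to the ball of radius $T$ about $x_0$. Consecutive points of this orbit are a bounded distance apart, so the orbit under $\sigma^n$ also has a bounded, and hence a convergent, subsequence.

Edelstein's theorem states that if a self-map of a metric space strictly decreases distances, and one of its orbits has a convergent subsequence, then it has a unique fixed point \cite{Edelstein}. By Lemma~\ref{lem:strict} this applies to $\sigma^n$. As $\sigma$ commutes with $\sigma^n$, it fixes this point and no other. So $f$ is realised, uniquely up to affine conjugacy.
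\end{proof}

\section{Deciding realisability}
\label{sec:deciding}

Fix a Thurston map $f_0$ of finite degree. There is a finite index subgroup $H \leq \Mod$ and a homomorphism $u \mapsto \tilde u$ from $H$ to $\Mod$ such that $u \circ f_0$ is isotopic to $f_0 \circ \tilde u$ \cite{KPS}. Then $f_0^*(uA) = \tilde u (f_0^* A)$, and so $f_0^*$ induces a map of finite graphs
\[ G/H \to G/\Mod, \]
which may collapse edges. As $\Mod$ acts freely on $G$, a path in $G$ is determined by its initial vertex and its image in $G/\Mod$. We call this image its \emph{word}.

\begin{theorem}
\label{thm:algorithm}
Fix a Thurston map $f_0$ of finite degree. Given a word $h \in \Mod$ of length $\ell$, we can decide whether $h \circ f_0$ is realised, and find either the polynomial or a Levy cycle, in $O(\ell^n)$ operations.
\end{theorem}

The output consists of a word $g$ together with an entry of a fixed finite list. The entry is either a realised map isotopic to $g^{-1} \circ h \circ f_0 \circ g$, with its polynomial, or a sequence of curves whose images under $g$ form a Levy cycle.

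\begin{proof}
Let $f = h \circ f_0$, so that $f^* = f_0^* \circ h^{-1}$, and fix a frame $A_0$. Start with a path of length $O(\ell)$ from $A_0$ to $h^{-1} A_0$, apply $f_0^*$ to it and precede it by a fixed path from $A_0$ to $f_0^* A_0$. This gives a path $p_0$ from $A_0$ to $A_1$ of length at most $k \in O(\ell)$. The path $p_j = (f^*)^j p_0$ joins $A_j$ to $A_{j+1}$ and is no longer.

At step $j$ we store only the word of $p_j$ and the image of $h^{-1} A_j$ in $G/H$. Lifting this word to $G/H$, starting at this vertex, gives the image of $h^{-1} p_j$. Its endpoint is the image of $h^{-1} A_{j+1}$, and its image under $G/H \to G/\Mod$ is the word of $p_{j+1}$. So each step takes $O(\ell)$ operations. We perform $N \in O(\ell^{n-1})$ steps, where $N$ is given by Theorem~\ref{thm:dichotomy} with $B_0 = A_1$.

Fix representatives for the finitely many $H$--orbits of frames and write $h^{-1} A_N = uB$, where $u \in H$ and $B$ is one of these. Let $g = hu$, so that $A_N = gB$. Then
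\[ g^{-1} \circ f \circ g \simeq f_0 \circ y \quad \textrm{where} \quad y = \tilde u^{-1} h u, \]
and $y^{-1} f_0^* B = g^{-1} A_{N+1}$. From the paths $p_0 \cdots p_{N-1}$ and $p_N$ we can therefore read off words for $g$ and $y$, of lengths $O(\ell^n)$ and $O(\ell)$ respectively.

If each line of $A_N$ meets each line of $A_{N+1}$ at most five times then $y$ lies in a finite set $Y$ which depends only on $f_0$. For each element of $Y$ we record in advance either the polynomial or a Levy cycle of the corresponding map. We can test whether $y \in Y$ in $O(\ell^2)$ operations, by solving the word problem as in \cite[Section~2.2]{Bell}. If it is then we read off the answer.

Otherwise, by Theorem~\ref{thm:dichotomy}, $f_0 \circ y$ has a Levy cycle among the finitely many curves which meet each line of $B$ at most twice. One such curve $c'$ is isotopic to a lift of another, $c$, if and only if $y(c')$ is isotopic to a lift of $c$ under $f_0$. This too can be tested in $O(\ell^2)$ operations, by computing the coordinates of $y(c')$ with respect to a triangulation \cite[Section~2.2]{Bell}. Any directed cycle of this relation is a Levy cycle.
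\end{proof}

Applying a word of length $m$ to a fixed curve produces a curve whose coordinates have $O(m)$ bits \cite[Section~2.2]{Bell}. So we also obtain the analogue for topological polynomials of Bell's bound on invariant multicurves:

\begin{corollary}
Fix $f_0$ of finite degree and an ideal triangulation of $\RR^2 - P$. If $h$ has word length $\ell$ and $h \circ f_0$ is not realised then it has a Levy cycle whose coordinates have $O(\ell^n)$ bits. \qed
\end{corollary}

\end{document}
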